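# A chromatic Serre theorem for finite complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a simply connected finite complex with nonzero reduced mod $p$ homology has nonzero $v_n$-periodic homotopy groups for infinitely many $n$. For several large classes, including all complexes of type at least 2, we prove nonvanishing at every height from the type onward. We also disprove, at every height $h\ge2$, Shi's conjecture that $T(h)$-local Lie algebras are the limit of the categories of $E_s$-algebras.

## 1. Introduction

Fix a prime $p$. For $n\ge1$ let $\Phi_n$ be the Bousfield–Kuhn functor, so that $\Phi_nX=0$ exactly when the $v_n$-periodic homotopy groups of $X$ vanish. The *type* of a finite complex $X$ is the least $m\ge0$ with $\widetilde K(m)_*X\ne0$. It is finite exactly when $\widetilde H_*(X;\mathbb F_p)\neq0$.

A finite spectrum of type $m$ has nonzero $v_n$-periodic homotopy for every $n\ge m$. For spaces, homology does not control periodic homotopy. For example, $\Phi_nBU=0$ for all $n\ge2$, although $\widetilde K(n)_*BU\ne0$; see [BHS]. Heuts asked whether, for a finite complex, vanishing at one height forces vanishing at all lower heights [H20, Question C.4]. Shi's paper [Sh] ends with this question.

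The best general result I know is due to Barthel, Heuts and Meier [BHM]. It says that a simply connected finite complex of finite chromatic type has nonzero periodic homotopy at *some* height $n\ge0$, where height 0 means rational homotopy. More is known for particular spaces, notably spheres [AM, BR].

Our first theorem is the chromatic analogue of Serre's theorem [Se] that such a complex has infinitely many nonzero homotopy groups.

**Theorem A.** *Let $X$ be a simply connected finite complex with $\widetilde H_*(X;\mathbb F_p)\ne0$. Then $\Phi_nX\ne0$ for infinitely many $n$.*

**Theorem B.** *Let $X$ be a simply connected finite complex of type $m<\infty$. Then $\Phi_nX\neq0$ for every $n\ge\max(m,1)$ in each of the following cases.*

- (a) *$m\ge2$.*
- (b) *$H^*(X;\mathbb Q)$ is not a Poincaré duality algebra.*
- (c) *Some map $S^k\to X$ with $k\ge3$ is nonzero on $\widetilde K(1)_*$. This holds if $X$ is 2-connected and $H_*(X;\mathbb Z)$ has no $p$-torsion.*
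- (d) *$X$ is rationally nontrivial and $p$ lies outside a finite set of primes depending only on $X$.*

Parts (a) and (b) follow from a restriction on any complex whose periodic homotopy vanishes at a single height.

**Theorem C.** *Let $X$ be a simply connected finite complex with $\Phi_nX=0$, and let $G=\Omega X$. Then $K(n)_*G$ has a nonnegative exhaustive filtration whose associated graded algebra is finitely generated and graded-commutative. In particular $K(n)_*G$ is Noetherian. Moreover, the dualizing spectrum $D_G=(\Sigma^\infty_+G)^{hG}$ has $K(n)$-homology of rank one.*

Without finiteness, height $n$ homology can come entirely from periodic homotopy of lower height. This refutes the main conjecture of [Sh]. Shi constructs a fully faithful functor
$$U_\infty\colon \mathrm{Alg}_{\mathrm{Lie}}(\mathrm{Sp}_{T(h)})\longrightarrow \lim_s \mathrm{Alg}^{\mathrm{nu}}_{E_s}(\mathrm{Sp}_{T(h)}),$$
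where the limit is along bar constructions, and conjectures that it is an equivalence.

**Theorem D.** *For every $h\ge2$, the functor $U_\infty$ is not essentially surjective.*

**What remains open.** I do not answer Heuts's question in full. An isolated vanishing height is not excluded for complexes of type 0 or 1 that satisfy the conclusion of Theorem C and fall outside Theorem B. Heights below the type are not treated, and neither is Shi's conjecture for $h=1$.

**Methods.** McGibbon and Neisendorfer [MN] derived a strengthening of Serre's theorem from the Sullivan conjecture. Proposition 3.1 is our substitute for that conjecture. It uses the blue-shift theorem of [6A] and the idea behind the Tate diagonal. Section 5 adapts to Morava $K$-theory the arguments about depth and elliptic Hopf algebras in [FHLT, FHT].

## 2. Preliminaries

A *test complex* is a finite pointed complex whose reduced integral homology is $p$-primary torsion. We write $Y\langle d\rangle$ for the $d$-connected cover of $Y$, and $D$ for Spanier–Whitehead duality.

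A space $Y$ is *$W$-null* if $Y\to\mathrm{Map}(W,Y)$ is an equivalence. Let $P_W$ be the corresponding localization. Its equivalences are closed under finite products and smash products. They are $K(i)$-equivalences whenever $W$ is $K(i)$-acyclic.

For each $n$, choose a highly suspended test complex $V_{n+1}$ of type $n+1$, and put $L_n=P_{V_{n+1}}$. We use the following standard facts [B94, B01].

- The map $Y\to L_nY$ is a $K(n)$-equivalence, and a $\Phi_i$-equivalence for $1\le i\le n$.
- If $V$ is a test complex of type $>n$, then for $k\gg0$ every space $L_nY$ is $\Sigma^kV$-null.
- The functor $\Phi_n$ preserves finite limits, is insensitive to connected covers, and satisfies $\Phi_n\Omega^\infty\simeq L_{T(n)}$.

If $Q$ is a test complex of type $m$, desuspending the evaluation map of its dual gives a finite complex $T$ and a *duality map* $Q\wedge T\to S^k$. This map is surjective on $\widetilde K(m)_*$.

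**Lemma 2.1.** *Let $Y$ be connected and $0\le a\le n$. Suppose $\Phi_jY=0$ for $a<j\le n$. If $V$ is a test complex of type $>a$, then $L_nY$ is $\Sigma^kV$-null for $k\gg0$.*

*Proof.* Use descending induction on the type $j$ of $V$, the case $j>n$ being known. After suspension, $V$ has a $v_j$-self-map $v\colon\Sigma^tV\to V$, whose cofibre has type $j+1$ [HS]. By induction, after further suspension the map
$$v^*\colon\mathrm{Map}_*(V,L_nY)\to\Omega^t\mathrm{Map}_*(V,L_nY)\tag{2.1}$$
is an equivalence. The homotopy groups of this mapping space are therefore $v_j$-periodic homotopy groups of $Y$, and these vanish. ∎

For $j=n$, the equivalence (2.1) needs no hypothesis on $Y$.

## 3. An equivariant constraint on finite complexes

Let $A$ be a finite abelian $p$-group of rank $r$. For a spectrum $M$ with $A$-action, let $\tau M$ be the $A$-geometric fixed points of its Borel completion. The functor $\tau$ is exact and kills objects induced from proper subgroups. It receives a natural map from $(-)^{hA}$.

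We use two results of Barthel, Hausmann, Naumann, Nikolaus, Noel and Stapleton [6A, Theorems 3.5 and 1.3].

1. If $n\ge r$ and $A$ acts trivially on Morava $E$-theory $E_n$, then the ring spectrum $\tau E_n$ has nonzero $K(n-r)$-homology.
2. Suppose a function $f$ on subgroups of $A$ satisfies $f(H)\le f(H')+\operatorname{rk}(H'/H)$ for all $H\subseteq H'$. Then some compact $p$-local $A$-spectrum has geometric $H$-fixed points of type $f(H)$ for every $H$.

The orbit space $Z/A$ of an $A$-CW complex is the homotopy colimit of $S\mapsto\mathrm{Map}_A(S,Z)$ over the opposite of the orbit category. In particular, a map that is a homology equivalence on all fixed point spaces is one on orbit spaces.

**Proposition 3.1.** *Let $m\ge1$ and $n=m+r$. Let $X$ be a connected finite complex with trivial $A$-action, and let $X\to Z$ be a map of $A$-CW complexes. Suppose that the map of nonequivariant mapping spaces*
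$$\mathrm{Map}(Z,L_nX)\to\mathrm{Map}(X,L_nX)$$
*is an equivalence. Then $X\to Z/A$ is injective on $K(m)_*$.*

*Proof.* Put $Y=L_nX$, with trivial action. Taking homotopy fixed points in the hypothesis, we extend $X\to Y$ to an $A$-map $Z\to\mathrm{Map}(EA,Y)$.

Write $E[T]=L_{K(n)}(E_n\otimes\Sigma^\infty_+T)$. For an orbit $S$, let $A$ act on $Y^S$ by permuting the factors. There are maps, natural in $S$,
$$\mathrm{Map}_A(S,Z)\to (Y^S)^{hA}\to\Omega^\infty E[Y^S]^{hA}\to\Omega^\infty\tau E[Y^S].\tag{3.1}$$

The diagonal $X\to X^S$ is the inclusion of the $A$-fixed points of a *finite* $A$-complex. Its cofibre therefore has finitely many cells, all induced from proper subgroups. Also $X^S\to Y^S$ is a $K(n)$-equivalence. Hence both maps
$$\tau E_n\otimes X_+\simeq\tau E[X]\to\tau E[X^S]\to\tau E[Y^S]$$
are equivalences, naturally in $S$.

So the target of (3.1) is a constant diagram, and (3.1) induces a map $Z/A\to\Omega^\infty(\tau E_n\otimes X_+)$. By construction, the resulting composite
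$$\Sigma^\infty_+X\to\Sigma^\infty_+Z/A\to\tau E_n\otimes X_+$$
is induced by the unit of $\tau E_n$. That unit is nonzero in $K(m)$-homology by result 1. The Künneth theorem shows that the composite is injective on $K(m)_*$. ∎

**Lemma 3.2.** *Let $m\ge1$ and $A=(C_p)^r$. There is a finite pointed $A$-complex $V$ such that $V$ is a test complex of type $m+r$ and $V/A$ is a test complex of type $m$.*

*Proof.* Apply result 2 with $f(H)=m+r-\operatorname{rk}H$. The resulting $A$-spectrum $F$ is $p$-power torsion, so it is compact integrally. Thus $F\oplus\Sigma F$ is a finite $A$-spectrum. After suspension by a representation, it is the suspension spectrum of a finite $A$-complex $V$. Each $V^H$ is a test complex of type $f(H)$. Hence $V/A$ is a test complex of type at least $m$.

Let $\mathcal P$ be the family of proper subgroups. The maps
$$V\to V\wedge\widetilde E\mathcal P\leftarrow V^A\wedge\widetilde E\mathcal P$$
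are $K(m)$-equivalences on all fixed point spaces. Since $V^A$ has type $m$, it remains to show that $\widetilde E\mathcal P/A$ is not $K(m)$-acyclic.

Checking fixed points gives $E\mathcal P\simeq\operatorname{hocolim}_{H\subsetneq A}E(A/H)$. So $E\mathcal P/A\simeq\operatorname{hocolim}_{H\subsetneq A}B(A/H)$. The $K(m)$-Euler characteristic of $B(C_p)^i$ is $p^{mi}$. Let $\mu$ be the Möbius function of the subgroup lattice. The reduced $K(m)$-Euler characteristic of $\widetilde E\mathcal P/A$ is then
$$\sum_{H\subseteq A}\mu(H,A)\,|A/H|^m=\sum_{i=0}^r(-1)^ip^{\binom i2}\binom ri_{\!p}\,p^{mi}=\prod_{i=0}^{r-1}(1-p^{m+i}),$$
which is nonzero. ∎

**Corollary 3.3.** *Let $X$ be a connected finite complex and $m\ge1$. Suppose that for every $k$, some map from a $k$-fold suspension to $X$ is nonzero on $\widetilde K(m)_*$. Then $\Phi_nX\ne0$ for all $n\ge m$.*

*Proof.* Suppose $\Phi_nX=0$. Take $V$ from Lemma 3.2 with $r=n-m$. By Lemma 2.1, we may suspend $V$ so that $L_nX$ is $V$-null. Put $Q=V/A$.

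A duality map for $Q$, together with the hypothesis, gives a map $g\colon Q\wedge T\to X$ that is nonzero on $\widetilde K(m)_*$. Let $Z$ be the mapping cone of $V\wedge T\to Q\wedge T\to X$. Then $X\to Z$ satisfies the hypothesis of Proposition 3.1. But $Z/A$ is the mapping cone of $g$, so $X\to Z/A$ is not injective on $K(m)_*$. ∎

*Proof of Theorem B(c).* There is an element of order $p$ in $\pi_{2l}S^3$, with $l\ge3$, whose complex $e$-invariant has order $p$. For odd $p$ take $\alpha_1$, and for $p=2$ take $\mu_3\in\pi_{12}S^3$ [To, Ad]. An extension $S^{2l}\cup_pe^{2l+1}\to S^3$ is surjective on $\widetilde K(1)_*$ [Ad, §12].

The source of this map has the form $S^3\wedge\Sigma T$. Iterating gives maps $S^3\wedge(\Sigma T)^{\wedge j}\to S^3$ that are surjective on $\widetilde K(1)_*$ for all $j$. Suspend them $k-3$ times, compose with $S^k\to X$, and apply Corollary 3.3.

If $H_*X$ has no $p$-torsion, the Atiyah–Hirzebruch spectral sequence for $K(1)_*X$ collapses. A bottom $p$-local cell then provides the required map. ∎

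**Reduction to finite $\pi_2$.** Let $X$ be simply connected and finite. Let $X'\to X$ be the torus bundle classified by a basis of $H^2(X;\mathbb Z)$. Then $X'$ is simply connected and finite, $\pi_2X'$ is finite, and $\Phi_nX'\simeq\Phi_nX$ for all $n$. If the torus is nontrivial, then $X'$ is rationally nontrivial, since otherwise $H^*(X;\mathbb Q)$ would be a polynomial ring.

*Proof of Theorem B(d).* Replace $X$ by $X'$. The rational Hurewicz theorem gives a map $S^k\to X'$ with $k\ge3$ that is nonzero on reduced rational homology. It has a stable retraction after inverting finitely many primes. Apply (c). ∎

## 4. Infinitely many heights for complexes of type at most one

A homology class need not come from a high suspension, so the single mapping cone of Corollary 3.3 may not kill it. We use an iterated construction that eventually kills every class, at the cost of a larger group.

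For a space $U$, let $\mathcal J_U$ be the $\infty$-category with objects $0$ and $1$, with $\mathrm{Map}(1,0)=U$, and with no other nonidentity morphisms. A diagram on $\mathcal J_U$ is a map $U\otimes D_1\to D_0$. Its colimit is the pushout of
$$D_0\leftarrow U\otimes D_1\to D_1 .$$
We identify the objects of $\mathcal J_U^{\,r}$ with subsets $J\subseteq\{1,\dots,r\}$.

Fix a pointed space $X$. A map $U\to Q$ defines a diagram $J\mapsto\mathrm{Map}(Q^J,X)$ on $\mathcal J_U^{\,r}$, in which a point of $U$ acts by evaluating a coordinate at its image in $Q$. These are unbased mapping spaces, pointed by the constant map. For a functor $F$ on pointed spaces, put
$$C_r(U,Q;F)=\operatorname*{colim}_{J\in\mathcal J_U^{\,r}}F\big(\mathrm{Map}(Q^J,X)\big).$$
There are natural maps $F(X)=C_0\to C_1\to\cdots$.

We omit $F$ when it is the forgetful functor to unpointed spaces. Thus $C_r(U,Q)$ is an iterated homotopy pushout of the spaces
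$$U^I\times\mathrm{Map}(Q^J,X),\qquad I\subseteq J\subseteq\{1,\dots,r\},\tag{4.1}$$
along projections and evaluations.

We need Heuts's theory at height one [H21, EHMM]. Write $\Phi=\Phi_1$, and let $\mathcal S_{v_1}$ be the $\infty$-category of $v_1$-periodic spaces. The functor $\Phi\colon\mathcal S_{v_1}\to\mathrm{Sp}_{K(1)}$ is monadic, with left adjoint $\Theta$, and
$$\Phi\Theta(M)\simeq\bigoplus_{k\ge1}\big(\mathrm{Lie}(k)\otimes M^{\otimes k}\big)_{h\Sigma_k}.\tag{4.2}$$
The functor $L_{K(1)}\Sigma^\infty$ on $\mathcal S_{v_1}$ preserves colimits, and $L_{K(1)}\Sigma^\infty\Theta\simeq\mathrm{id}$.

For a suitable $d\ge4$, the image of a space $Y$ in $\mathcal S_{v_1}$ is obtained from $Y\langle d\rangle$ by applying $L_1$, passing to the $p$-torsion part, and taking the $d$-connected cover. These steps are $K(1)$-equivalences. The monadic resolution therefore gives a natural equivalence
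$$F_0(Y):=L_{K(1)}\Sigma^\infty Y\langle d\rangle\simeq\big|(\Phi\Theta)^\bullet\,\Phi Y\big|.\tag{4.3}$$

**Lemma 4.1.** *If $Q$ is a test complex of type 1, then $\operatorname{colim}_rC_r(Q,Q;F_0)=0$.*

*Proof.* The functors $F$ to $\mathrm{Sp}_{K(1)}$ with $\operatorname{colim}_rC_r(Q,Q;F)=0$ form a localizing subcategory. The localizing subcategory generated by the functors $\Phi^{\otimes k}$, $k\ge1$, is closed under tensor products. It therefore contains $F_0$, by (4.2) and (4.3). So it suffices to treat $F=\Phi^{\otimes k}$.

Since $\Phi$ preserves finite limits, $\Phi\,\mathrm{Map}(Q^J,X)\simeq\Phi X\otimes D(Q^J_+)$. Consequently
$$C_r(Q,Q;\Phi^{\otimes k})\simeq(\Phi X)^{\otimes k}\otimes\Xi^{\otimes r},$$
where $\Xi$ is the pushout of
$$\mathbb S\xleftarrow{\ \mathrm{ev}\ }Q_+\otimes D(Q^k_+)\xrightarrow{\ \mathrm{pr}\ }D(Q^k_+)$$
and $\mathrm{ev}$ is evaluation on the diagonal. The transition maps are given by tensoring with $\iota\colon\mathbb S\to\Xi$.

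Choose $y\ne0$ in the kernel of $K(1)_*Q\to K(1)_*$. Choose $z\in K(1)^*(Q^k)$, pulled back from the first factor, that pairs with $y$ to give 1. Then $\mathrm{ev}_*(y\otimes z)=1$ and $\mathrm{pr}_*(y\otimes z)=0$. Hence $\iota$, and so every transition map, is zero on $K(1)_*$. ∎

**Proposition 4.2.** *Theorem A holds if $\widetilde K(1)_*X\ne0$.*

*Proof.* By the reduction in §3, we may assume that $\pi_2X$ is finite.

We first check that $X\langle d\rangle\to X$ is surjective on $K(1)_*$. This map is a composite of principal fibrations with fibres $K(\pi_iX,i-1)$. By [RW], the $K(1)$-homology of each fibre is a union of finite étale $K(1)_*$-algebras, so $K(1)_*$ is flat over it. The bar spectral sequence computing the homology of each base is thus concentrated in $\mathrm{Tor}_0$, which gives surjectivity. Choose $x\in\widetilde K(1)_*X\langle d\rangle$ with nonzero image in $K(1)_*X$.

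Suppose that $\Phi_jX=0$ for all $j>a$, where $a\ge1$. Let $A=(C_p)^a$. By Lemma 3.2, there is an $A$-complex $V$ of type $a+1$ with $Q=V/A$ of type 1. After suspension, $Q$ has a $v_1$-self-map $\Sigma^tQ\to Q$. By Lemma 4.1, $x$ dies in $K(1)_*C_r(Q,Q;F_0)$ for some $r\ge1$. Fix this $r$ and put $n=ar+1$.

By Lemma 2.1, $L_nX$ is $V'$-null for $V'=\Sigma^{lt}V$ with $l$ large. Put $Q'=V'/A$. The iterated self-map $Q'\to Q$ is a $K(1)$-equivalence. It induces maps
$$C_r(Q',Q';F_0)\leftarrow C_r(Q',Q;F_0)\to C_r(Q,Q;F_0)$$
under $F_0(X)$. The first is an equivalence because $F_0$ inverts $\Phi$-equivalences, by (4.3). The second is an equivalence because each $(Q')^I\to Q^I$ is a $K(1)$-equivalence. So $x$ also dies in $C_r(Q',Q';F_0)$. Using the natural map $F_0\to L_{K(1)}\Sigma^\infty_+$, we conclude that
$$X\to C_r(Q',Q')\quad\text{is not injective on }K(1)_*.\tag{4.4}$$

Now form $Z=C_r(V',Q')$ as an iterated homotopy pushout of $A^r$-spaces. In (4.1), the group acts coordinatewise on $(V')^I$ and trivially on the mapping space. Then $Z/A^r=C_r(Q',Q')$.

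Since $L_nX$ is $V'$-null, the functor $\mathrm{Map}(-,L_nX)$ inverts every projection in this diagram. Collapsing the pushouts one coordinate at a time shows that it inverts $X\to Z$. The group $A^r$ has rank $n-1$, so Proposition 3.1 contradicts (4.4). ∎

## 5. The loop space at a vanishing height

In this section $K=K(n)$, with a fixed $E_1$-structure. We set $v_n=1$ and regard $K_*$-modules as $\mathbb Z/(2p^n-2)$-graded vector spaces over $\Bbbk=\mathbb F_p$.

At $p=2$, the interchange map on $K_*(Y\times Z)$ differs from the usual one by a term involving $Q_{n-1}\otimes Q_{n-1}$. The operation $Q_{n-1}$ has odd degree and so strictly lowers skeletal filtration. This term therefore disappears in every associated graded object below.

### A nilpotence lemma

Let $W$ be a test complex of type $n$, with a map $W\to S^r$ that is surjective on $\widetilde K_*$. Put $N=P_W$. Call a class in $\widetilde K_*Y$ *negligible* if it dies in $\widetilde K_*NY$.

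Negligibility is preserved by all maps and reflected by $N$-equivalences. If $x$ is negligible, so is $x\wedge z$ for any $z$, because $Y\wedge Z\to N(Y\wedge Z)$ factors through $NY\wedge Z$. The generator of $\widetilde K_*S^r$ is negligible. Hence so is every class in an $r$-fold suspension.

**Lemma 5.1.** *If $Y$ is a connected finite complex, then for $j\gg0$ every class in $\widetilde K_*(Y^{\wedge j})$ is negligible.*

*Proof.* For any connected space $Y$, let $B_iY$ be the $i$-th stage of the bar construction $B\Omega Y\simeq Y$. Then $B_1Y=\Sigma\Omega Y$ and $B_iY/B_{i-1}Y=\Sigma^i(\Omega Y)^{\wedge i}$. Let $F_i\subseteq\widetilde K_*Y$ be the image of $\widetilde K_*B_iY$. This filtration is exhaustive. A smash product of $r$ classes from $F_1$ comes from an $r$-fold suspension, so it is negligible.

Call $z\in\widetilde K_*Z$ *primitive* if the reduced diagonal kills it. We claim:
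$$x\in F_i,\quad i\ge2,\quad z\text{ primitive}\quad\Longrightarrow\quad x\wedge z\in F_{i-1}.\tag{5.1}$$
Lift $x$ to $\tilde x\in\widetilde K_*B_iY$, and apply the assembly map $B_iY\wedge Z\to B_i(Y\wedge Z)$. On top quotients this is the $i$-fold suspension of
$$(\Omega Y)^{\wedge i}\wedge Z\xrightarrow{1\wedge\Delta}(\Omega Y\wedge Z)^{\wedge i}\to\big(\Omega(Y\wedge Z)\big)^{\wedge i}.$$
Since $\Delta_*z=0$, the image of $\tilde x\wedge z$ lifts to $B_{i-1}(Y\wedge Z)$. This proves (5.1).

Now let $Y$ be finite, with one vertex. We use induction on $s=\dim Y$, the case $s=0$ being trivial. Let $Y'$ be the $(s-1)$-skeleton, and choose $j$ such that all classes of $Z'=(Y')^{\wedge j}$ are negligible. Put $Z=Y^{\wedge j}$.

By cellular approximation, the reduced diagonal of $Y$ factors through $Y'\wedge Y'$. So that of $Z$ factors through $Z'\wedge Z'$. The image $P$ of $\widetilde K_*Z$ in $\widetilde K_*NZ$ therefore consists of primitives.

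Since $P$ is finite-dimensional, it lies in some $F_i$. By (5.1), $P^{\otimes i}$ lies in $F_1$. Hence $P^{\otimes ir}$ consists of negligible classes. The map $Z^{\wedge ir}\to(NZ)^{\wedge ir}$ is an $N$-equivalence, so all classes of $Z^{\wedge ir}$ are negligible. The same then holds for all higher smash powers of $Y$. ∎

### Proof of Theorem C

Model $G=\Omega X$ by a topological group. It is connected and of finite type, and $\Phi_nG=0$. Put $H=K_*G$.

By Lemma 2.1, we can choose $W\to S^r$ above so that $L_nG$ is $W$-null. Since $G\to L_nG$ is a $K$-equivalence, *every map to $G$ kills negligible classes*.

**Step 1: subalgebras generated by commutators.** Let $Y\to G$ be a finite skeleton of a CW model with one vertex. The commutator $c\colon G\wedge G\to G$ gives a map $c_w\colon Y^{\wedge|w|}\to G$ for each bracketing $w$ of $|w|\ge1$ letters. Let $H_Y\subseteq H$ be the subalgebra generated by the images of all the $(c_w)_*$.

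By Lemma 5.1, there is a $j$ such that $c_w$ is zero on $\widetilde K_*$ whenever $|w|\ge j$. Thus $H_Y$ is the image of the homology of the James construction on the finite complex $\bigvee_{|w|<j}Y^{\wedge|w|}$. In particular it is a finitely generated sub-bialgebra.

Choose odd integers $\epsilon_1>\dots>\epsilon_{j-1}>0$. Give an $s$-cell of $Y^{\wedge|w|}$ the weight $\epsilon_{|w|}s$, and let weights add on products. This filters the homology of the James construction, and hence its quotient $H_Y$. Cellular approximation of diagonals shows that it is a bialgebra filtration. So $\operatorname{gr}H_Y$ is a finitely generated connected graded Hopf algebra.

We claim that $\operatorname{gr}H_Y$ is graded-commutative. Let $Z_1$ and $Z_2$ be the wedge summands indexed by $u$ and $w$. Take $a\in\widetilde K_*Z_1$ and $b\in\widetilde K_*Z_2$. By the identity $gh=c(g,h)hg$, the product $ab$ is the image of $a\otimes b$ under
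$$Z_1\times Z_2\xrightarrow{\ \delta\ }(Z_1\wedge Z_2)\times Z_2\times Z_1\xrightarrow{\ c_{[u,w]}\cdot c_w\cdot c_u\ }G,$$
where $\delta(g,h)=(g\wedge h,h,g)$.

For the weights inherited from $Z_1$ and $Z_2$, the map $\delta_*$ does not raise weight. The component of $\delta_*(a\otimes b)$ with first factor 1 contributes $\pm ba$ modulo lower weight. All other components have first factor in $\widetilde K_*(Z_1\wedge Z_2)$. On that factor, $c_{[u,w]}$ either vanishes or strictly lowers weight, because $\epsilon_{|u|+|w|}<\min(\epsilon_{|u|},\epsilon_{|w|})$. This proves the claim.

By Borel's theorem [MM, 7.11], $\operatorname{gr}H_Y$ is a finite tensor product of polynomial, truncated polynomial and exterior algebras on one generator. Hence $\mathrm{Ext}^*_{\operatorname{gr}H_Y}(\Bbbk,\operatorname{gr}H_Y)$ is one-dimensional.

Lift a finite type free resolution of $\Bbbk$ over $\operatorname{gr}H_Y$ to a filtered free resolution over $H_Y$. Its dual complex has an exhaustive filtration that is bounded below in each degree. It follows that
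$$\chi_Y:=\mathrm{Ext}^*_{H_Y}(\Bbbk,H_Y)\quad\text{is one-dimensional.}$$

**Step 2: the tower of Ext groups.** Let $H_i$ and $\chi_i$ be these objects for the $i$-skeleton of $G$. The $H_i$ increase and have union $H$.

Both $H$ and $H_{i+1}$ are free over $H_i$. To see this, give all three the filtration induced by the skeletal filtration of $H$. The associated graded objects are connected Hopf algebras, so the Milnor–Moore theorem [MM, 4.4] gives bases for them over $\operatorname{gr}H_i$, and these bases lift.

Since $\Bbbk$ has a finite type free resolution over $H_i$, we obtain
$$M_i:=\mathrm{Ext}^*_{H_i}(\Bbbk,H)\cong\chi_i\otimes_{H_i}H .$$
This is countable and lies in a single cohomological degree. The restriction $M_{i+1}\to M_i$ is a nonempty sum of shifted copies of the map
$$\rho_i\colon\chi_{i+1}\to\mathrm{Ext}^*_{H_i}(\Bbbk,H_{i+1})\cong\chi_i\otimes_{H_i}H_{i+1}.$$
Each $\rho_i$ is zero or injective. The bar resolution gives a Milnor sequence expressing $\mathrm{Ext}_H^*(\Bbbk,H)$ in terms of $\lim M_i$ and $\lim^1M_i$.

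**Step 3: finiteness of $X$.** Because $X=BG$ is finite, there is a natural equivalence
$$(M\otimes D_G)_{hG}\simeq M^{hG}\tag{5.2}$$
for every spectrum $M$ with $G$-action [Kl]. Taking $M=K$ shows that $K_*D_G\ne0$.

Put $R=K\otimes G_+$. Since $(-)^{hG}$ is a finite limit, $K\otimes D_G\simeq R^{hG}\simeq\mathrm{Hom}_R(K,R)$, and this spectrum has countable homotopy groups. Consider the conditionally convergent spectral sequence
$$\mathrm{Ext}_H^*(\Bbbk,H)\Longrightarrow K_*D_G .$$

If infinitely many $\rho_i$ were zero, its $E_2$-page would vanish, which is impossible. So the $M_i$ eventually form a decreasing sequence of subspaces of some $M_{i_0}$, all in one cohomological degree. The $E_2$-page then occupies at most two adjacent lines, and the spectral sequence collapses. It follows that
$${\lim}^1M_i=\operatorname{coker}\big(M_{i_0}\to\lim_iM_{i_0}/M_i\big)$$
is countable. This forces the sequence $M_i$ to stabilize, since otherwise the limit on the right is uncountable.

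So $\rho_i$ is an isomorphism for large $i$. Then $H_{i+1}$ has rank one over $H_i$, and so equals $H_i$. Thus $H=H_i$ for large $i$. Step 1 gives the required filtration of $H$, and $K_*D_G\cong\chi_i$ has rank one. ∎

## 6. Proofs of Theorem B(a), B(b) and Theorem A

Suppose $X$ is simply connected and finite, with $\Phi_nX=0$. Put $E=E_n$, $C=E^{X_+}$ and $\omega=L_{K(n)}(E\otimes D_G)$.

By Theorem C and [HMS], the underlying $E$-module of $\omega$ is a shift of $E$. By (5.2), $\omega_{hG}\simeq C$. Hence
$$\pi_*\mathrm{Hom}_E(\omega,E)^{hG}\cong\pi_*\mathrm{Hom}_E(C,E).\tag{6.1}$$
This isomorphism is $\pi_*C$-linear, by naturality of (5.2) for equivariant endomorphisms of $E$. Any equivariant equivalence from $\omega$ to a shift of $E$ freely generates the left side as a $\pi_*C$-module.

*Proof of B(b).* Invert all nonzero elements of $E_0$ to obtain an $E$-algebra $F$ whose coefficients form a graded field. Consider the Atiyah–Hirzebruch spectral sequence for $\mathrm{Hom}_F(\omega\otimes_EF,F)^{hG}$. Its $E_2$-page has rank $\dim H^*(X;\mathbb Q)$. By (6.1), so does its abutment. It therefore collapses.

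Thus $\omega\otimes_EF$ is equivariantly equivalent to a shift of $F$. By (6.1), the dual of $H^*(X;F_*)$ is free of rank one over $H^*(X;F_*)$. So $H^*(X;\mathbb Q)$ has one-dimensional socle, which means that it is a Poincaré duality algebra. ∎

*Proof of B(a).* Assume $n\ge m\ge2$. Let $e\colon\omega\to E$ be the equivariant map corresponding under (6.1) to the augmentation $C\to E$. Its underlying map is the composite
$$\omega\xrightarrow{\ \alpha\ }\omega_{hG}\simeq C\xrightarrow{\ \beta\ }E .$$
Since $X$ is rationally trivial, $\alpha$ and $\beta$ are equivalences after inverting $p$. So $\omega\simeq E$, and $e$ is multiplication by a unit times $p^a$ for some $a\ge0$.

Localize at the prime ideal $(p)\subset E_0$, so that the coefficient ring in degree zero becomes a discrete valuation ring. For modules with homotopy of finite length, put
$$\ell(M)=\operatorname{length}\pi_0M-\operatorname{length}\pi_1M .$$
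This is additive in cofibre sequences.

The localization inverts $v_1$, so it kills the reduced $E$-homology and $E$-cohomology of $X$. Hence $\operatorname{cofib}\beta$ becomes zero. The Atiyah–Hirzebruch spectral sequence for $\operatorname{cofib}\alpha$ has the same $E^2$-page as the one for $\widetilde E_*X$. Hence $\ell(\operatorname{cofib}\alpha)=0$. It follows that $a=\ell(\operatorname{cofib}e)=0$.

So $e$ is an equivalence before localization, and it freely generates the module (6.1). But the augmentation is annihilated by $\widetilde E^*X\subset\pi_*C$. Therefore $\widetilde E^*X=0$, which contradicts $n\ge m$. ∎

*Proof of Theorem A.* If $X$ has type at most 1, apply Proposition 4.2. Otherwise apply Theorem B(a). ∎

## 7. Proof of Theorem D

Let $h\ge2$ and $L=L_{T(h)}$. We identify nonunital algebras with augmented ones. In the limit, the category of $E_0$-algebras is $\mathrm{Sp}_{T(h)}$.

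We use Heuts's equivalence between $T(h)$-local Lie algebras and $\mathcal S_{v_h}$. The objects of $\mathcal S_{v_h}$ are certain $c$-connected $V_{h+1}$-null spaces, for a fixed $c$. By the construction in [Sh, §2.2], the $E_s$-component of $U_\infty(M)$ is
$$U_s(M)=L\Sigma^\infty_+\big((\Omega^sM)\langle c\rangle\big).$$

Choose a finite spectrum $V$ of type $h$, and a map of spaces $q\colon W\to S^r$ that stabilizes to the evaluation $\Sigma^r(DV\otimes V)\to\mathbb S^r$. Then $V\otimes q$ is split surjective and $V\otimes Dq$ is split injective. By (2.1), we may suspend so that $\mathrm{Map}_*(W,M)$ is an infinite loop space for every $M\in\mathcal S_{v_h}$.

An augmented $E_{2r}$-algebra $R$ has a natural suspension map on augmentation ideals,
$$\sigma_R\colon\Sigma^r\overline R\to\overline{\mathrm{Bar}^rR}.$$
If $R=L\Sigma^\infty_+Y$ for a connected $2r$-fold loop space $Y$, this map is induced by $\Sigma^rY\to B^rY$.

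**Lemma 7.1.** *If $R=U_{2r}(M)$ and $V\otimes\sigma_R=0$, then $M$ is contractible.*

*Proof.* Put $Y=(\Omega^{2r}M)\langle c\rangle$ and $Z=B^rY=(\Omega^rM)\langle c+r\rangle$. Applying $\Phi_h$ to the unit $\mathrm{id}\to\Omega^\infty\Sigma^\infty$ gives a natural map $\eta\colon\Phi_h\to L\Sigma^\infty$. It is split injective on infinite loop spaces.

The composite $Z\to\Omega^rM\to\mathrm{Map}_*(W,M)$ induces $\Phi_hM\otimes Dq$ on $\Phi_h$. This is split injective after tensoring with $V$. By naturality, $V\otimes\eta_Z$ is split injective.

On the other hand, the assembly map $\Sigma^r\Phi_hY\to\Phi_hZ$ is an equivalence, so $\eta_Z$ factors through $\sigma_R$. Hence $V\otimes\Phi_hZ=0$. Thus $\Phi_hM=0$, and $M$ is contractible. ∎

We now adapt the example of $BU$ from [BHS]. Put
$$Y_s=\Omega^\infty\tau_{>h+1}\Sigma^{-s}K(1),\qquad R_s=L\Sigma^\infty_+Y_s .$$
The infinite loop map $BY_{s+1}\to Y_s$ has fibre a point or $K(\mathbb Z/p,h+1)$. The latter is $T(h)$-acyclic [CSY]. We obtain equivalences $\mathrm{Bar}\,R_{s+1}\simeq R_s$, so $(R_s)$ is an object of Shi's limit.

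This object is nonzero. Indeed, $\Phi_1Y_0\simeq K(1)$ is a retract of $L_{K(1)}\Sigma^\infty Y_0$, so $Y_0$ is not $K(1)$-acyclic. By Bousfield's theorem [B99], a $K(h)$-acyclic space is $K(1)$-acyclic. So $Y_0$ is not $K(h)$-acyclic, and hence not $T(h)$-acyclic.

Since $h\ge2$, the space $W\wedge Y_{2r}$ is $K(1)$-acyclic. It is also $(h+1)$-connected. The composite
$$W\wedge Y_{2r}\xrightarrow{\ q\wedge1\ }\Sigma^rY_{2r}\to Y_r$$
is therefore null. As $V\otimes q$ is split surjective, $V\otimes\sigma_{R_{2r}}=0$.

If $(R_s)\simeq U_\infty(M)$, then $M$ is contractible by Lemma 7.1, and so $(R_s)$ is zero. This contradiction proves Theorem D. ∎
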